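\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CW}{\mathcal W}
\newcommand{\CI}{\mathcal I}
\newcommand{\CF}{\mathcal F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Integrality of quaternionic modular forms]{The integrality problem for quaternionic modular forms on exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic modular form of congruence level with algebraic Fourier coefficients has bounded denominators. The integrality problem asks whether the same is true for quaternionic modular forms on the exceptional groups $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$, whose symmetric spaces have no invariant complex structure. We prove that it is true for cusp forms of every level and every discrete series weight. Together with Pollack's algebraicity theorem, this shows that these spaces of cusp forms on $F_4$, $E_6$, $E_7$ and $E_8$ have bases whose Fourier coefficients are algebraic integers. We also prove, in every weight, a Sturm bound for the primitive coefficients that is uniform in the prime. The main tool is a descent from quaternionic forms to holomorphic forms on a tube domain.
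\end{abstract}

\maketitle

\section{Introduction}

The arithmetic theory of holomorphic modular forms starts from two facts. The space of forms of given weight and congruence level is spanned by forms with algebraic Fourier coefficients, and the coefficients of each such form have a common denominator. The second fact is what allows one to reduce modular forms modulo a prime. It does not follow formally from the first, as forms on non-congruence subgroups show, and its usual proofs rely on integral models of Shimura varieties or on explicit formulas.

In this paper we prove the second fact for quaternionic cusp forms on exceptional groups, where there is no Shimura variety.

\subsection{Quaternionic modular forms and the integrality problem}
Let $J$ be either $\Q$ or the Jordan algebra $H_3(C)$ of Hermitian $3\times3$ matrices over a positive definite composition algebra $C$ over $\Q$. Its dimension $n$ is $1,6,9,15$ or $27$. Attached to $J$ is an adjoint $\Q$-group $G$, of type $G_2,F_4,E_6,E_7$ or $E_8$ respectively, whose real points form the quaternionic real form.

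Modular forms of weight $\ell\ge1$ on $G$ are the automorphic forms attached to the quaternionic representations of Gross and Wallach \cite{GW}. These representations are in the discrete series exactly when $\ell\ge n+1$. The Fourier coefficients of such forms were introduced for $G_2$ by Gan, Gross and Savin \cite{GGS}, using \cite{Wa}, and the explicit Fourier expansion for all $G$ is due to Pollack \cite{P20}. A cusp form $\varphi$ has coefficients $a_w(\varphi)\in\C$, where $w$ runs over the rational points of a vector space $W$ with a quartic form $D$. We call $\varphi$ \emph{algebraic} if $a_w(g\varphi)\in\Qb$ for all $w$ and all $g\in G(\A_f)$.

Pollack proved that the cusp forms of weight $\ell$ are spanned by algebraic ones when $J=H_3(C)$ \cite{P24}, and when $J=\Q$ and $\ell\ge6$ is even \cite{P22}. This leads to the following question.

\medskip
\noindent{\bf Integrality Problem:} {\sl Do the Fourier coefficients of an algebraic cusp form on $G$ have bounded denominators?}
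\medskip

As far as we know, integrality has so far been obtained only for forms whose coefficients are given by explicit formulas, such as the exceptional theta lifts in \cite{P22}.

\subsection{The main result and the holomorphic descent}
Fix a compact open subgroup $K=\prod_qK_q$ of $G(\A_f)$ containing $G_2(\widehat\Z)$, and an open normal subgroup $K'=\prod_qK'_q$ of $K$. For a prime $p$, we write $|\cdot|_p$ for any extension of the $p$-adic absolute value to $\Qb$.

\begin{thm}\label{main}
Let $\varphi$ be an algebraic cusp form on $G$ of weight $\ell\geq 1$, fixed by $K'$.
\begin{itemize}
\item[(a)] Let $L\subset W(\Q)$ be a lattice. There is a constant $D_0$, depending only on $G,\ell,K,K'$ and $L$, such that for every prime $p$ and every $w\notin pL\otimes\Z_p$,
$$|a_w(\varphi)|_p\le\max\{\,|a_{w'}(k\varphi)|_p\ :\ k\in K,\ 0<D(w')\le D_0\,\}.$$
\item[(b)] If $\ell\ge n+1$, there is an integer $B\ge1$ such that $B\,a_w(\varphi)$ is an algebraic integer for every $w$.
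\item[(c)] Suppose that $J=H_3(C)$ and $\ell\ge n+1$, or that $J=\Q$ and $\ell\ge6$ is even. Then the cusp forms of weight $\ell$ and level $K'$ have a basis $\{\varphi_i\}$ such that all $a_w(k\varphi_i)$, $k\in K$, are algebraic integers.
\end{itemize}
\end{thm}

Part (a) is the core of the paper. Its proof uses the Fourier--Jacobi coefficient of $\varphi$ along a long root group. We show that the leading term of this coefficient at infinity is a holomorphic modular form on the tube domain of $J$. Its Fourier coefficients are finite sums of the numbers $a_w(\varphi)$, with $w$ running along a line.

The individual terms are recovered by twisting these sums with roots of unity. A single modulus large enough to separate the terms would make the Sturm bound on the tube domain useless. We use instead all roots of unity of order at most $Q$ and prime to $p$. There are about $Q^2$ of them, while the Sturm bound grows only by a factor $Q$. This gain drives an induction. Part (b) then follows from Part (a) and the integrality of Hecke operators on cohomology.

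The closest earlier work is \cite{P24}. There Pollack combines Fourier--Jacobi coefficients along two other parabolic subgroups with reduction theory and an archimedean Sturm bound, in order to prove the convergence of formal Fourier expansions; compare \cite{BR} for Siegel modular forms. We follow this general plan with a $p$-adic absolute value and a different descent. The auxiliary descent called Case II below is one of the two in \cite{P24}; see also \cite{KY} for $G_2$. The Fourier--Jacobi expansion along a long root group was studied from another point of view in \cite{Na}. The formalism of Fourier--Jacobi coefficients is that of \cite{Ik,GRS}, and their relation to coefficients attached to larger nilpotent orbits is as in \cite{JLS}. In \S\ref{tube} we borrow the restriction to modular curves from \cite{PY} and the counting of leading exponents from \cite{Ok}.

The paper is organized as follows. In \S\ref{forms} we recall the Fourier expansion. In \S\ref{descent} we construct the holomorphic descents, and in \S\ref{tube} we study them modulo $p$. Part (a) of Theorem \ref{main} is proved in \S\ref{sturm}, and Parts (b) and (c) in \S\ref{integrality}.

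\section{Quaternionic modular forms and their Fourier coefficients}\label{forms}

\subsection{Notation}
We refer to \cite{P20} for the structure theory in this section. Write $\det$ for the cubic norm of $J$, $x^\#$ for the adjoint and $(x,y)$ for the trace form. Put $\tr x=(x,1)$ and $x\times y=(x+y)^\#-x^\#-y^\#$. For $J=\Q$ this means $\det x=x^3$, $x^\#=x^2$ and $(x,y)=3xy$. Let $\CH$ be the tube domain of elements of $J(\C)$ with positive definite imaginary part.

The group $G$ contains the split group $G_2$. A maximal split torus of $G_2$ grades the Lie algebra of $G$ by the root system of type $G_2$. The long root groups are one-dimensional and the short ones are isomorphic to $J$. Let $P=MN$ be the Heisenberg parabolic subgroup, $Z$ the center of $N$, and $\nu$ the character by which $M$ acts on $Z$. The modulus character of $P$ is $|\nu|^{n+2}$. We have $N=U_0U_1U_2U_3Z$, where the root groups $U_i$ have coordinates $x_0,x_3\in\Q$ and $x_1,x_2\in J$. Let $t(\lambda,\eta)$ be the element of the torus that acts on $U_i$ by $\lambda\eta^{3-i}$. Then $\nu(t(\lambda,\eta))=\lambda^2\eta^3$.

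Let $W$ be the space of linear forms on $N/Z$, with the right action $(wm)(u)=w(mum^{-1})$ of $M$. We write $w=(a,b,c,d)$ for the form $ax_0+(b,x_1)+(c,x_2)+dx_3$, and we put
$$p_w(z)=a\det z+(b,z^\#)+(c,z)+d .$$
One of the two root groups in $M$ is $V=\{v(\xi):\xi\in J\}$, where $p_{wv(\xi)}(z)=p_w(z+\xi)$. Let $M^1$ be the semisimple group generated by $V$ and its opposite. The representation $W$ of $M^1$ is irreducible and symplectic. The stabilizer $P_1\subset M^1$ of the line $U_0$ is a parabolic subgroup with unipotent radical $V$.

Finally, $U_3=\{u_3(x)\}$ and its opposite $\bar U_3=\{\bar u_3(x)\}$ are the upper and lower unipotent subgroups of a copy $S_3$ of $\SL_2$ in $G_2$. Its diagonal element with entries $r,r^{-1}$ is $s(r)=t(r^2,r^{-1})$, so that
$$(a,b,c,d)\,s(r)=(a/r,\ b,\ rc,\ r^2d).$$

\subsection{Positive elements}
The quartic form satisfies $D(wm)=\nu(m)^2D(w)$. It is normalized by
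$$D(a,0,c,d)=-a^2d^2-4a\det c,\qquad D(0,b,0,d)=-4d\det b .$$
Put
$$H(w)=b^\#-ac,\qquad h(w)=\det H(w).$$
The element $H(w)$ is unchanged by the action of $v(\xi)$ and of $s(r)$. If $a\ne0$, then
\begin{equation}\label{normal}
w=(a,0,-H(w)/a,d')\,v(b/a),\qquad a^2D(w)=4h(w)-a^4d'^2,
\end{equation}
where $d'-d$ depends only on $a,b,c$.

An element of $W(\R)$ is called \emph{positive} if it is the real part of $\lambda(1,z,z^\#,\det z)$ for some $\lambda\in\C^\times$ and $z\in\CH$. The positive elements form a single orbit of $\R_{>0}\times M^1(\R)^0$. If $w$ is positive, then $D(w)>0$, the element $H(w)=|\lambda|^2(\operatorname{Im}z)^\#$ is positive definite, and $p_w$ has no zero on $\CH$. In particular, for $\xi\in J(\R)$ the polynomial $r\mapsto p_w(\xi+r\cdot1)$ has only real roots.

By \cite{BHC}, the elements of a lattice in $W(\Q)$ with $0<D\le D_0$ lie in finitely many orbits of any arithmetic subgroup of $M^1(\Q)$.

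\subsection{The Fourier expansion}
Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{-2\pi ix}$. Let $K_\infty$ be the maximal compact subgroup used in \cite{P20}; it meets $S_3(\R)$ in $\mathrm{SO}(2)$. A modular form of weight $\ell$ is an automorphic form with values in the representation $\mathbf V_\ell=\mathrm{Sym}^{2\ell}\C^2$ of $K_\infty$ that is $K_\infty$-equivariant and annihilated by the Schmid operator.

\begin{thm}[Pollack \cite{P20}]\label{expansion}
If $\varphi$ is a cusp form of weight $\ell\geq1$, its constant term along $Z$ is
$$\varphi_Z(g_fg_\infty)=\sum_{w\in W(\Q)\ \mathrm{positive}}a_w(g_f\varphi)\,\CW_w(g_\infty).$$
For $u\in N(\R)$, $m\in M(\R)$ and $k\in K_\infty$, the functions $\CW_w$ satisfy
$$\CW_w(umgk)=\psi_\infty(w(u))\,\nu(m)^\ell|\nu(m)|\,k^{-1}\CW_{wm}(g),$$
and in a fixed basis $\{\mathbf e_j\}$ of $\mathbf V_\ell$,
$$\CW_w(1)=\sum_{|j|\le\ell}\Big(\frac{|\alpha|}{\alpha}\Big)^{j}K_j(2\pi|\alpha|)\,\mathbf e_j,\qquad \alpha=p_w(i\cdot1).$$
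\end{thm}

It follows that for $u\in N(\A_f)$ and $m\in M(\Q)$,
\begin{equation}\label{equiv}
a_w(u\varphi)=\psi(w(u))a_w(\varphi),\qquad a_{wm}(\varphi)=\nu(m)^\ell|\nu(m)|\,a_w(m\varphi).
\end{equation}
Here and below, rational elements act on forms through $G(\A_f)$. Since $\varphi$ is bounded, we also have $a_w(g\varphi)\ll D(w)^{(\ell+1)/2}$, uniformly in $g\in G(\A_f)$.

\section{The holomorphic descents}\label{descent}

\subsection{The two cases}
We treat two Fourier--Jacobi coefficients together. Each is given by a unipotent group $U=YX$, a character $\psi_Y$ of $Y(\A)$, a group $S$ normalizing $U$, elements $t_\eta$ commuting with $S$, and a subset $\CI$ of $W$.

\smallskip
\noindent{\bf Case I.} Fix $a\in\Q_{>0}$. Let $Y=U_0U_1Z$, $\psi_Y=\psi(ax_0)$, $X=V\bar U_3$ and $t_\eta=t(\eta^{-1},\eta)$. Let $S$ be the simply connected cover of the group generated by $U_2$ and its opposite. The Weyl element of $S_3$ conjugates $N$ to $U$ and $M^1$ to the image of $S$. The symmetric space of $S$ is $\CH$, on which $U_2$ acts by translations. Let $\CI$ be the set of positive elements $(a,0,-T,d)$. For these, $T$ is positive definite. Put
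$$\kappa=\ell+1-\frac{n+3}{6}.$$
Weights on $\CH$ refer to the automorphy factor that equals $\det z$ for the inversion.

\smallskip
\noindent{\bf Case II.} Fix a positive definite $b\in J$. Let $Y=U_0U_1U_2Z$, $\psi_Y=\psi((b,x_1))$, $X=V$, $t_\eta=t(1,\eta)$ and $S=S_3$. The group $S$ acts on the upper half plane, with $U_3$ acting by translations. Let $\CI$ be the set of elements $(0,b,0,-T)$ with $T>0$; they are all positive. In this case we read $(T,z)$ as $Tz$ and $\tr T$ as $T$. Put
$$\kappa=\ell+1-\frac n2 .$$

In both cases $U$ has a Heisenberg quotient, in which $X$ and $Y$ give complementary Lagrangians. In Case II this holds because $\xi\mapsto b\times\xi$ is invertible. Let $\omega$ be the Weil representation of $U(\A)\rtimes\widetilde S(\A)$ on $\mathcal S(X(\A))$ attached to $\psi_Y$, where $\widetilde S(\A)$ is the pullback of the metaplectic double cover.

\subsection{The archimedean calculation}

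\begin{lem}\label{limit}
There are a positive function $c(\eta)$, a non-zero vector $\mathbf e\in\mathbf V_\ell$, a positive semi-definite quadratic form $R$ on $X(\R)$, and $\epsilon>0$, such that for all $w\in\CI(\R)$ and $x\in X(\R)$,
$$\lim_{\eta\to\infty}c(\eta)\CW_w(xt_\eta)=e^{-2\pi\tr T}e^{-2\pi R(x)}\,\mathbf e .$$
Moreover $\|c(\eta)\CW_w(xt_\eta)\|\ll e^{-\epsilon\sqrt{\tr T}}$, uniformly in $w$, $x$ and $\eta\ge1$.
\end{lem}

\begin{proof}
Write $p_w(\xi+r\cdot1)=a_0\prod_j(r-r_j)$ with $r_j$ real. In Case I there are three roots and $a_0=a$. In Case II there are two roots and $a_0=\tr b$. Comparing coefficients gives
$$\frac{a_0}2\sum_jr_j^2=R_0(\xi)+\tr T,\qquad
R_0(\xi)=\begin{cases}\frac a2(\xi,\xi)&\text{in Case I},\\[2pt]
\frac{(b,\xi\times1)^2}{2\tr b}-(b,\xi^\#)&\text{in Case II}.\end{cases}$$
We have $R_0\ge0$; in Case II this follows on letting $T\to0$.

In Case I, write $x=v(\xi)\bar u_3(y)$ and put $\rho=(1+y^2/\eta^2)^{1/2}$. The Iwasawa decomposition in $S_3(\R)$ gives
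$$xt_\eta=v(\xi)\,u_3\Big(\frac y{\eta^2\rho^2}\Big)\,t\Big(\frac1{\eta\rho^2},\eta\rho\Big)\,k,$$
where $k\in\mathrm{SO}(2)$. As $\eta\to\infty$, both $k$ and the factor in $U_3$ tend to $1$. In Case II, write $x=v(\xi)$ and put $\rho=1$.

In both cases the value of $\nu$ on the torus factor is $\nu(t_\eta)/\rho$. The number $\alpha$ that enters Theorem \ref{expansion} is a positive multiple of $p_w(\xi+i\eta\rho)$, with
$$|\alpha|=a_0\eta^2\rho\prod_j\Big(1+\frac{r_j^2}{\eta^2\rho^2}\Big)^{1/2}.$$
As $\eta\to\infty$, the phase $\alpha/|\alpha|$ tends to a fixed power of $i$, and $|\alpha|-a_0\eta^2$ tends to $R(x)+\tr T$. Here $R(x)=R_0(\xi)+ay^2/2$ in Case I, and $R=R_0$ in Case II. Since $K_j(2\pi u)\sim\frac12u^{-1/2}e^{-2\pi u}$ as $u\to\infty$, the limit formula holds with
$$c(\eta)=\nu(t_\eta)^{-\ell-1}\,\eta\, e^{2\pi a_0\eta^2}.$$

For the bound, note that $\rho\ge1$, and that for $\eta\ge1$,
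$$|\alpha|-a_0\eta^2\ \ge\ a_0\eta^2\Big(\sqrt{1+\tfrac{2\tr T}{a_0\eta^2}}-1\Big)\ \ge\ a_0\Big(\sqrt{1+\tfrac{2\tr T}{a_0}}-1\Big).$$
Now use $K_j(2\pi u)\ll u^{-1/2}e^{-2\pi u}$ for $u\ge a_0$.
\end{proof}

\subsection{Modularity of the descents}
For a cusp form $\varphi$ of weight $\ell$ and $\Phi\in\mathcal S(X(\A_f))$, define
\begin{equation}\label{deff}
f_{\varphi,\Phi}(z)=\sum_{w\in\CI(\Q)}\Big(\int_{X(\A_f)}a_w(x\varphi)\overline{\Phi(x)}\,dx\Big)e^{2\pi i(T,z)} .
\end{equation}
Only elements $w$ of a lattice contribute. By \eqref{normal}, finitely many of them have a given $T$.

\begin{prop}\label{modular}
For $\gamma\in S(\Q)$ we have $f_{\varphi,\Phi}|_\kappa\gamma^{-1}=\pm f_{\gamma\varphi,\,\omega(\gamma)\Phi}$. Thus $f_{\varphi,\Phi}$ is a holomorphic modular form of weight $\kappa$ and congruence level.
\end{prop}

The sign reflects only the choice of lifts of $\gamma$ to the double covers.

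\begin{proof}
Let $K_S$ be the preimage of $K_\infty$ in $\widetilde S(\R)$. It acts on $\mathbf V_\ell$ through a circle. This is clear in Case II. In Case I it holds because $K_S$ fixes the non-zero projection of the Lie algebra of $U_0$ to the factor $\mathfrak{su}(2)$ acting on $\mathbf V_\ell$. So we may choose a linear form $\mu$ on $\mathbf V_\ell$ that is a $K_S$-eigenvector and has $\mu(\mathbf e)\neq0$. Let $\Phi_\infty$ be a Gaussian that is a $K_S$-eigenvector. Then $\int e^{-2\pi R}\,\overline{\Phi_\infty}\neq0$, because a convergent complex Gaussian integral does not vanish.

Let $\theta$ be the theta series of $\Phi'=\Phi_\infty\otimes\Phi$. For $g\in\widetilde S(\A)$, put
$$F_\eta(g)=c(\eta)\int_{U(\Q)\backslash U(\A)}\mu\big(\varphi(ugt_\eta)\big)\,\overline{\theta(ug)}\,du ,$$
with $t_\eta$ placed at the real place. Since $t_\eta$ commutes with $S$, the function $F_\eta$ is left $S(\Q)$-invariant and transforms under $K_S$ by a character independent of $\eta$.

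The $\psi_Y$-coefficient of $\varphi$ is the part of the expansion of $\varphi_Z$ with $w\in\CI(\Q)$. Unfolding $\theta$ therefore gives
$$F_\eta(g)=\sum_{w\in\CI(\Q)}\int_{X(\A)}a_w(x_fg_f\varphi)\,c(\eta)\,\mu\big(\CW_w(x_\infty g_\infty t_\eta)\big)\,\overline{\omega(g)\Phi'(x)}\,dx .$$
Take $g_\infty=ul$. Here $u$ is the translation by $x'$, and $l$ lies in the identity component of the corresponding Levi subgroup of $S(\R)$ and sends $i$ to $iy'$. The element $u$ normalizes $Y$ and preserves $\psi_Y$. Hence it multiplies the term of $w$ by $\psi_\infty(w(u))=e^{2\pi i(T,x')}$.

The element $l$ maps into $M$, normalizes $X$ and preserves $\CI(\R)$. After conjugating $x_\infty$ by $l$, its effect is to replace $\CW_w$ by
$$\nu(l)^{\ell+1}\,|\det\nolimits_X\Ad(l)|^{1/2}\,\CW_{wl},$$
and passing from $w$ to $wl$ replaces $\tr T$ by $(T,y')$. The scalar factor is a positive character of $l$, and we evaluate it on the central torus. In Case I take $l=t(y^{3/2},y^{-1/2})$, so that $y'=y\cdot1$; the factor is $y^{3(\ell+1)/2-(n+3)/4}$. In Case II take $l=s(y^{1/2})$; the factor is $y^{(\ell+1)/2-n/4}$. Thus it equals $(\det y')^{\kappa/2}$, where $\det y'$ means $y'$ in Case II.

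By Lemma \ref{limit} and the polynomial growth of the coefficients, dominated convergence applies. By the Iwasawa decomposition, $F_\eta$ converges pointwise to a function $F$. It is left $S(\Q)$-invariant, has a weight $\kappa'$ under $K_S$, and satisfies
$$F(ul\,g_f)=c_0\,(\det y')^{\kappa/2}f_{g_f\varphi,\,\omega(g_f)\Phi}(x'+iy'),\qquad c_0\ne0 .$$
If $F=0$, there is nothing to prove. Otherwise, invariance under $\gamma\in S(\Q)$ shows that $|j(\gamma,z)|^{\kappa-\kappa'}$ is a quotient of holomorphic functions, where $j$ is the automorphy factor. This forces $\kappa'=\kappa$, and the proposition follows.
\end{proof}

\section{The descents modulo $p$}\label{tube}

In this section we are in Case I. For a Fourier series $f=\sum c(T)e^{2\pi i(T,z)}$ with algebraic coefficients, put $\|f\|_p=\sup_T|c(T)|_p$. Fix a total order on $J$ that is compatible with addition and refines the order by trace. The \emph{leading exponent} of a non-zero series is its least exponent. It is additive on products.

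For an arithmetic group $\Gamma\subset S(\Q)$, the space $M_k(\Gamma)$ of holomorphic forms of integral weight $k\ge1$ satisfies
\begin{equation}\label{dim}
\dim M_k(\Gamma)\le C_\Gamma k^n
\end{equation}
by \cite{BB}.

\begin{lem}\label{test}
There are modular forms $E,\Delta_1,\dots,\Delta_n$ of weight $4$ for an arithmetic subgroup of $S(\Q)$, with integer coefficients and leading coefficient $1$, such that $E$ has leading exponent $0$ and the leading exponents $T_1,\dots,T_n$ of the $\Delta_i$ are linearly independent.
\end{lem}

\begin{proof}
For $J=\Q$ our weight $4$ is the classical weight $12$, and we take $E_4^3$ and $\Delta$.

Otherwise, embed $C$ in the definite octonions $\mathbb O$. On the tube domain of $H_3(\mathbb O)$, Kim \cite{Kim} constructed a form $E'$ of weight $4$ with constant term $1$. Its other coefficients lie in $240\Z$, and equal $240$ at the primitive positive semi-definite exponents of rank one. Put $\Delta'(z)=(E'(z)-E'(2z))/240$.

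Let $e_1,\dots,e_n$ be a basis of $J$ consisting of idempotents of rank one. Let $g_i$ be the quadratic representation of $(1-e_i)+\varepsilon e_i$, with $\varepsilon>0$ rational. The exponent $T$ of $\Delta'$ gives an exponent of $\Delta'(g_iz)$ with trace $(T,1-e_i)+\varepsilon^2(T,e_i)$. Unless $T$ is a multiple of $e_i$, the first term is bounded below by a positive constant. So for small $\varepsilon$ there is a unique exponent of least trace. It is a multiple of $e_i$, and its coefficient is $1$. Take $E$ and $\Delta_i$ to be the restrictions of $E'$ and $\Delta'(g_iz)$ to $\CH$.
\end{proof}

\begin{lem}\label{bounded}
Suppose that $f=f_{\varphi,\Phi}$ has algebraic coefficients. Then these lie in a number field, and $\|f\|_p<\infty$.
\end{lem}

\begin{proof}
We may assume $f\ne0$. Then $f^6$ is a non-constant form of integral weight $6\kappa$, so $\kappa>0$. By \eqref{dim}, the forms $f^{24},E,\Delta_1,\dots,\Delta_n$ satisfy a homogeneous polynomial relation, and we may take its coefficients in $\Qb$. Monomials of equal degree in $E$ and the $\Delta_i$ have distinct leading exponents. Hence the relation has the form
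$$A_rf^r+\dots+A_0=0,\qquad A_r\neq0,\quad A_i\in\Qb[E,\Delta_1,\dots,\Delta_n].$$
Thus $f$ has finitely many Galois conjugates, which proves the first assertion.

For $x\in J$, put $f^x(\tau)=f(x+\tau\cdot1)$, and define $A_i^x$ likewise. By Proposition \ref{modular}, $f^x$ is an elliptic modular form of integral or half-integral weight and congruence level. So $\|f^x\|_p<\infty$; see \cite{SS}. The norm $\|\cdot\|_p$ is multiplicative on bounded power series. If $A_r^x\ne0$, it follows that
$$\|f^x\|_p\le\max\Big(1,\ \max_i\|A_i\|_p\big/\|A_r^x\|_p\Big).$$

Let $f_m$ be the part of $f$ with $\tr T=m$, and let $A$ be a fixed non-zero part of $A_r$ of the same kind. Both are Laurent polynomials on a torus. The torsion points of order prime to $p$ are Zariski dense modulo $p$. So there is an $x\in J$ with $|f_m(x)|_p=\|f_m\|_p$ and $|A(x)|_p=\|A\|_p$. Therefore $\|f_m\|_p\le\max(1,\max_i\|A_i\|_p/\|A\|_p)$ for all $m$.
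\end{proof}

\begin{prop}\label{slope}
Let $\Gamma\subset S(\Q)$ be arithmetic. There is a constant $\sigma=\sigma(\Gamma,\ell)>0$ with the following property. Let $f_1,\dots,f_r$ be series \eqref{deff} with algebraic coefficients, such that $\Gamma$ permutes $f_1^6,\dots,f_r^6$. Then for every $p$, the number $\max_i\|f_i\|_p$ is attained by a coefficient with $\tr T\le\sigma$.
\end{prop}

The point is that $\sigma$ is independent of $r$, of $p$ and of the index $a$.

\begin{proof}
We may shrink $\Gamma$ so that the forms of Lemma \ref{test} belong to $M_4(\Gamma)$. Put $t_0=\max_i\tr T_i$, and fix an integer $m\ge8^nn!\,C_\Gamma$.

Let $F\in M_k(\Gamma)$, $k\geq 1$, have coefficients in a number field and $\|F\|_p=1$. Let $T$ be the leading exponent of its reduction. We claim that
\begin{equation}\label{order}
4\tr T\le mkt_0 .
\end{equation}
Consider the following forms of weight $8mk$:
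$$F^{4j}\,\Delta_1^{j_1}\cdots\Delta_n^{j_n}\,E^{\,2mk-jk-\sum j_i},\qquad 0\le j\le m,\quad \sum j_i\le mk .$$
Their reductions have leading exponents $4jT+\sum j_iT_i$. If \eqref{order} fails, these are distinct, so the forms are linearly independent. Then $(m+1)(mk)^n/n!\le C_\Gamma(8mk)^n$, contrary to the choice of $m$. This proves the claim.

We may assume that the $f_i$ are not all zero. By Lemma \ref{bounded}, we may scale them by a common constant so that $\max_i\|f_i\|_p=1$. Suppose that exactly $u$ of them have norm $1$. The $u$-th elementary symmetric function of the $f_i^6$ lies in $M_{6\kappa u}(\Gamma)$. Its reduction is the product of the reductions of those $u$ sixth powers. By \eqref{order}, one of these $u$ series has a unit coefficient with $4\tr T\le m\kappa t_0$.
\end{proof}

\section{The Sturm bound}\label{sturm}

In this section we prove Part (a) of Theorem \ref{main}. All constants depend only on $G,\ell,K,K'$ and $L$. In particular, they do not depend on $p$.

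\subsection{Admissible elements}
Let $\Omega$ be the finite set $K\varphi$, and let $\Gamma_M=M^1(\Q)\cap K$. Put
$$A(w)=\max_{\varphi'\in\Omega}|a_w(\varphi')|_p .$$
By \eqref{equiv}, we have $A(w\gamma)=A(w)$ for $\gamma\in\Gamma_M$. Since $t(-1,1)\in K$, we also have $A(-w)=A(w)$. Let $L_0$ be the lattice of those $w$ for which $\psi\circ w$ is trivial on $N(\A_f)\cap K'$. It is $\Gamma_M$-stable, and $A(w)=0$ unless $w$ is positive and lies in $L_0$.

Write $a(w)$ for the first coordinate of $w$. Since $\Gamma_M$ is Zariski dense in $M^1$, there is a finite set $\CF\subset\Gamma_M$ such that the linear forms $w\mapsto a(w\gamma)$, $\gamma\in\CF$, span the dual of $W$.

Fix integral models of all the groups and coordinates above, away from finitely many primes. Call an odd prime $p$ \emph{good} if these models have good reduction at $p$, if $K'_p=K_p=G(\Z_p)$, if $L$ and $L_0$ both complete to $W(\Z_p)$, and if the linear forms above generate the dual of $W(\Z_p)$. Almost all primes are good, and for them we put $e_p=0$.

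For each other prime, choose $e_p$ so large that every $w\notin pL\otimes\Z_p$ has $\operatorname{ord}_pa(w\gamma)\le e_p$ for some $\gamma\in\CF$. Then choose $r$ with $a(p^rL_0)\subset p^{e_p+1}\Z_p$, and enlarge $\CF$ so that it maps onto the image of $\Gamma_M$ in $\operatorname{Aut}(L_0/p^rL_0)$.

Now fix $p$. We call $w$ \emph{admissible} if it is positive, lies in $L_0$, and satisfies $\operatorname{ord}_pa(w)\le e_p$. In particular $|a(w)|\gg1$. By construction:
\begin{itemize}
\item[(i)] every positive $w\in L_0$ outside $pL\otimes\Z_p$ has an admissible $\Gamma_M$-translate;
\item[(ii)] if $w$ is admissible and $\gamma\in\Gamma_M$, then $w\gamma\gamma'$ is admissible for some $\gamma'\in\CF$.
\end{itemize}

\subsection{The inductive step}

\begin{prop}\label{step}
There is a constant $C$ with the following property. If $w$ is admissible and $h(w)\ge C|a(w)|^3$, then
$$A(w)\le\sup\{A(w'):\ w'\text{ admissible},\ h(w')\le h(w)/2\},$$
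where an empty supremum is $0$.
\end{prop}

\begin{proof}
We may assume that $w=(a,b,c,d_0)$ with $a>0$. Write $H=H(w)$ and $h=h(w)$. Let $\A_f^p$ be the ring of finite adeles away from $p$. We will use the following identities in $S_3(\Q_q)$, for $|x|_q>1$:
\begin{equation}\label{iw}
u_3(x)\in\bar u_3(1/x)\,s(x)\,\SL_2(\Z_q),\qquad
\bar u_3(x)\in u_3(1/x)\,s(1/x)\,\SL_2(\Z_q).
\end{equation}

\emph{Step 1: a bound for the descents.}
Let $a'>0$ be rational with $\operatorname{ord}_pa'=\operatorname{ord}_pa$, and consider Case I with index $a'$. Give $X(\Q_q)\cap K'_q$ volume $1$ for all $q$. We use test functions $\Phi=\Phi^p\otimes\Phi_p$ of the following kind. The values of $\Phi^p$ are algebraic and integral at all primes above $p$, and $\Phi_p$ is the characteristic function of $v(b/a')(X(\Q_p)\cap K'_p)$. We claim that there is a constant $\sigma$ such that, for $\varphi'\in\Omega$,
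\begin{equation}\label{step1}
\|f_{\varphi',\Phi}\|_p\le\sup\{A(w'):\ w'\text{ admissible},\ h(w')\le(\sigma a')^3\}.
\end{equation}

If $p$ is good, then $\Phi_p$ is the characteristic function of $X(\Z_p)$, and $S(\Z_p)$ fixes it up to sign. For each of the other primes, $a'$ lies in a fixed compact subset of $\Q_p^\times$ and $b/a'$ lies in a fixed compact subset of $J(\Q_p)$. So a fixed open subgroup of $S(\Q_p)$ fixes $\Phi_p$ up to sign. For $q\ne p$, the standard formulas show that the Weil representation preserves the functions whose values are integral over $\Z[1/q]$.

Hence there is a single arithmetic group $\Gamma\subset S(\Q)$, mapping into $K$, that preserves the set of pairs $(\varphi',\Phi)$ for all $p$ and $a'$. Its orbits are finite, by smoothness. By Propositions \ref{modular} and \ref{slope}, it suffices to bound the coefficients with $\tr T\le\sigma$ of all the series $f_{\varphi',\Phi}$.

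Such a coefficient is a linear combination, with $p$-integral coefficients, of numbers
$$a_{w_1}\big(v(\xi)\bar u_3(y)\varphi'\big),\qquad w_1=(a',0,-T,d),\quad \xi\in J(\A_f),\quad y\in\A_f^p .$$
Let $q_1$ be the denominator of $y$; it is prime to $p$. By \eqref{iw} and the density of $J(\Q)$ in $J(\A_f)$,
$$v(\xi)\bar u_3(y)\in N(\A_f)\,s(q_1)v(\xi_1)\,K\qquad\text{for some }\xi_1\in J(\Q).$$
By \eqref{equiv}, the absolute value of our number is at most $A(w')$, where $w'=w_1s(q_1)v(\xi_1)$. We have $a(w')=a'/q_1$ and $H(w')=a'T$. So either $A(w')=0$ or $w'$ is admissible, and $h(w')=a'^3\det T\le(\sigma a')^3$. This proves \eqref{step1}.

\emph{Step 2: twisted sums.}
Fix an integer $N_0\ge1$ such that the last coordinates of elements of $L_0$ lie in $N_0^{-1}\Z$. For $\varphi'\in\Omega$, consider the Laurent polynomial
$$\Pi(\zeta)=\sum_{d\in N_0^{-1}\Z}a_{(a,b,c,d)}(\varphi')\,\zeta^{N_0d}.$$
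Let $\zeta$ be a root of unity whose order $m$ is prime to $p$. There is an $x\in\A_f^p$, with denominator $q_0$ dividing $m$, such that $\zeta^{N_0d}=\psi(dx)$ for all $d\in N_0^{-1}\Z$. Thus
$$\Pi(\zeta)=\sum_{d\in\Q}a_{(a,b,c,d)}(u_3(x)\varphi').$$
By \eqref{iw}, we can write $u_3(x)=s(1/q_0)\bar u_3(y)k$ with $y\in\A_f^p$ and $k\in K$. Put $a'=aq_0$. Applying \eqref{equiv} first to $s(1/q_0)$, and then to the factor $v(b/a')$ in \eqref{normal}, we get
$$|\Pi(\zeta)|_p=\Big|\sum_{d\in\Q}a_{(a',0,-H/a',d)}\big(v(b/a')\bar u_3(y)k\varphi'\big)\Big|_p .$$
The sum on the right is the coefficient of $f_{k\varphi',\Phi}$ at $T=H/a'$, where $\Phi$ is the characteristic function of $v(b/a')\bar u_3(y)(X(\A_f)\cap K')$. Put
$$Q=\frac{(h/2)^{1/3}}{\sigma a}.$$
If $m\le Q$, then \eqref{step1} shows that $|\Pi(\zeta)|_p$ is at most the supremum in the proposition.

\emph{Step 3: interpolation.}
By \eqref{normal}, the exponents occurring in $\Pi$ lie in a set of at most $1+4N_0h^{1/2}/a^2$ consecutive integers. If $Q\ge1$, the number of roots of unity of order at most $Q$ and prime to $p$ is $\gg Q^2$, uniformly in $p$. Now $Q^2\gg h^{2/3}/a^2$. Since $a\gg1$ and $h\ge Ca^3$, both $h$ and $h^{2/3}/a^2$ are large when $C$ is large. So for a suitable $C$, there are at least $1+4N_0h^{1/2}/a^2$ such roots of unity.

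These roots of unity are distinct modulo $p$, so their Vandermonde determinants are $p$-adic units. Hence every coefficient of $\Pi$ is a $p$-integral linear combination of the values $\Pi(\zeta)$ bounded in Step 2. This applies in particular to $a_w(\varphi')$.
\end{proof}

\subsection{Reduction theory}
It remains to treat the orbits to which Proposition \ref{step} does not apply.

\begin{lem}\label{reduction}
There is a finite set $\mathcal C\subset M^1(\Q)$ such that, for every positive $w$, there are $\gamma\in\Gamma_M$ and $\delta\in\mathcal C$ with
$$h(w\gamma\delta)\,h(w\gamma\gamma')\ll D(w)^3\qquad\text{for all }\gamma'\in\CF .$$
\end{lem}

\begin{proof}
Fix a positive $w_0$ with $D(w_0)=1$, and write $w=D(w)^{1/4}w_0m$ with $m\in M^1(\R)^0$. Let $u_0$ span $U_0$, and give $(N/Z)(\R)$ a norm invariant under $K_\infty\cap M^1(\R)$.

The polynomial $h$ has degree $6$ and is a semi-invariant of $P_1$. By \eqref{normal}, its character is the square of the character of $P_1$ on $U_0$. Also $h>0$ on the orbit of $w_0$ under the maximal compact subgroup. The Iwasawa decomposition therefore gives $h(w_0g)\asymp\|gu_0\|^2$ for $g\in M^1(\R)^0$.

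By reduction theory \cite{Bo}, there are a finite set $\mathcal C$ and a Siegel set, relative to a minimal parabolic subgroup contained in $P_1$, such that $g=m\gamma\delta$ lies in the Siegel set for some $\gamma\in\Gamma_M$ and $\delta\in\mathcal C$. Since $u_0$ is a highest weight vector, $\|gu_0\|$ is comparable to the smallest eigenvalue of the torus component of $g$. The operator norm $\|g\|$ is comparable to the largest one. These two eigenvalues are reciprocal, because the representation is self-dual. Hence $\|gu_0\|\,\|g\|\ll1$.

Finally, $h(w\gamma\delta)\ll D(w)^{3/2}\|gu_0\|^2$ and $h(w\gamma\gamma')\ll D(w)^{3/2}\|g\|^2$.
\end{proof}

\begin{proof}[Proof of Part (a) of Theorem \ref{main}]
Let $A_0$ be the maximum of $A(w')$ over $0<D(w')\le D_0$, where $D_0$ is to be chosen. By (i), it suffices to prove $A(w)\le A_0$ for admissible $w$. We argue by induction on $h(w)$, which lies in a discrete set of positive numbers.

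We may assume that $h(w)$ is minimal among the admissible $\Gamma_M$-translates of $w$. By Proposition \ref{step}, we may also assume that $h(w)<C|a(w)|^3$. Then \eqref{normal} gives
$$D(w)\le4h(w)/a(w)^2\ll h(w)^{1/3}.$$
Take $\gamma$ and $\delta$ as in Lemma \ref{reduction}, and $\gamma'$ as in (ii). By minimality, $h(w\gamma\gamma')\ge h(w)\gg D(w)^3$. Hence $w_1=w\gamma\delta$ satisfies $h(w_1)\ll1$. Note that $w_1$ lies in one of the finitely many lattices $L_0\delta$.

If $a(w_1)\ne0$, then $D(w)=D(w_1)\ll1$ by \eqref{normal}. So $A(w)\le A_0$ if $D_0$ is large enough.

Otherwise $w_1=(0,b,c,d)$, where $b^\#$ is positive definite and $(\det b)^2=h(w_1)\ll1$. Replacing $w$ by $-w$ if necessary, we may assume that $b$ is positive definite. We are free to translate $w_1$ by $P_1(\Q)\cap\delta^{-1}K'\delta$, since this only changes $\gamma$. By \cite{BHC}, applied to the derived group of the Levi subgroup, we can move $b$ into a fixed finite set. The element $v(\xi)$ adds $b\times\xi$ to $c$, so we can then move $c$ into a fixed finite set.

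Write $c=b\times\xi$. Then $w_1=(0,b,0,-T)v(\xi)$, with $D(w_1)=4T\det b$. Consider Case II, with $\Phi$ the characteristic function of $v(\xi)(V(\A_f)\cap\delta^{-1}K'\delta)$ divided by its volume. By \eqref{equiv}, for $\varphi'\in\Omega$,
$$f_{\delta^{-1}\varphi',\Phi}(z)=\sum_{T'>0}a_{(0,b,0,-T')v(\xi)\delta^{-1}}(\varphi')\,e^{2\pi iT'z}.$$
By Proposition \ref{modular}, this is an elliptic modular form whose weight and congruence level lie in a fixed finite set. It has bounded denominators \cite{SS}. Sturm's theorem \cite{St}, applied to its square, shows that its norm $\|\cdot\|_p$ is attained at some $T'\ll1$. The corresponding index has $D=4T'\det b\ll1$. The coefficient at $T$ is $a_{w\gamma}(\varphi')$, so again $A(w)\le A_0$ if $D_0$ is large enough.
\end{proof}

\section{On the integrality problem}\label{integrality}

In this section we prove Parts (b) and (c) of Theorem \ref{main}. Assume that $k=\ell-n-1\ge0$. What remains is to control the coefficients whose index is divisible by a high power of $p$.

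Put $z_q=t(q,1)\in M(\Q_q)$. It acts on $W$ as multiplication by $q$, and $\nu(z_q)=q^2$. Let $E_k$ be the rational representation of $G$ whose highest weight is $k$ times the highest root. The eigenvalues of $z_q$ on $E_k$ are of the form $q^j$ with $|j|\le2k$. Fix a lattice in $E_k$ that is the direct sum of its intersections with these eigenspaces.

After shrinking $K'$ at finitely many primes, we may assume that $K'$ preserves this lattice and that each $K'_q$ is of one of two kinds. Either $K'_q=G(\Z_q)$ is hyperspecial and $P$ has good reduction, or $K'_q$ has an Iwahori factorization with respect to $P$ and its opposite. Define
$$T_q=q^{2k}\sum_{g\in K'_qz_qK'_q/K'_q}g .$$

The quaternionic discrete series of weight $\ell$ has the infinitesimal character of $E_k$ \cite{GW}. Hence the cusp forms of weight $\ell$ and level $K'$ embed Hecke-equivariantly in the cohomology of $G(\Q)\backslash G(\A)/K_\infty K'$ with coefficients in $E_k\otimes\C$; see \cite{BW,Bo81}. Since $q^{2k}z_q^{\pm1}$ preserves the lattice at $q$, every $T_q$ preserves the image of the integral cohomology. So the ring generated by all the $T_q$ acts on these cusp forms through a finitely generated $\Z$-module.

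Let $\Lambda$ be the module generated by $\varphi$ under this ring. It is a finitely generated abelian group of algebraic cusp forms, stable under all $T_q$.

\begin{proof}[Proof of Part (b) of Theorem \ref{main}]
For a positive $w\in W(\Q)$, $m\in M(\Q_p)$ and $\varphi'\in\Lambda$, put
$$A(w,m,\varphi')=|\nu(m)|_p^{\ell+1}\,|a_w(m\varphi')|_p .$$
We show that $A(w,m,\varphi')\le B_p$, with constants $B_p$ that equal $1$ for almost all $p$ and do not depend on the choice of $|\cdot|_p$. Taking $m=1$ then proves Part (b).

Let $N_p=N(\Q_p)\cap K'_p$. Let $L_p$ be the lattice of elements of $W(\Q_p)$ whose character is trivial on $N_p$. By \eqref{equiv}, $A(w,m,\varphi')=0$ unless $wm\in L_p$.

Suppose first that $wm\notin pL_p$. Choose finitely many representatives $m_i$ for $M(\Q)\backslash M(\A_f)/(M(\A_f)\cap K')$, and write $m\in\gamma m_i(M(\A_f)\cap K')$ with $\gamma\in M(\Q)$. By \eqref{equiv},
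$$A(w,m,\varphi')=|\nu(m_{i,p})|_p^{\ell+1}\,|a_{w\gamma}(m_i\varphi')|_p ,\qquad w\gamma\notin pL_pm_{i,p}^{-1}.$$
As $p$ varies, the lattices $L_pm_{i,p}^{-1}$ are the completions of one lattice in $W(\Q)$. Apply Part (a) to these lattices and to the forms $m_i\varphi'$, with $\varphi'$ in a finite generating set of $\Lambda$. Only finitely many algebraic numbers occur on the right side of Part (a). This gives constants $B_p$ as required, valid whenever $wm\notin pL_p$.

We prove the same bound for $wm\in pL_p$ by induction on $\operatorname{ord}_p\nu(m)$. For fixed $w$ this integer is bounded below, because $D(wm)=\nu(m)^2D(w)$. Write $m=m_1z_p$, so that $wm_1\in L_p$. Then $N_p$ acts trivially on the functional $a_w(m_1\,\cdot\,)$, and
\begin{equation}\label{hecke}
a_w(m_1T_p\varphi')=p^{2k}\sum_O|O|\,a_w(m_1g_O\varphi').
\end{equation}
Here $O$ runs over the $N_p$-orbits on $K'_pz_pK'_p/K'_p$, and $g_O$ is a representative of $O$. The orbit of $z_p$ has $p^{2n+4}$ elements, so it contributes $p^{2\ell+2}a_w(m\varphi')$. If $K'_p$ has an Iwahori factorization, there is no other orbit.

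Suppose that $K'_p$ is hyperspecial. We may take $g_O=u\,m_O$ with $u\in N(\Q_p)$ and $m_O\in M(\Q_p)$. Put $j=\operatorname{ord}_p\nu(m_O)$. Write also $g_O=k_1z_pk_2$ with $k_1,k_2\in K_p'$, and let $e$ generate the Lie algebra of $Z$ over $\Z_p$. The vector $\Ad(g_O^{-1})e$ has valuation $-j$, so $j\le2$. If $j=2$, then the component of $\Ad(k_1^{-1})e$ along $e$ is a unit. This means that $k_1\in P(\Z_p)\bar N(\Z_p)$, where $\bar N$ is opposite to $N$, and so $O$ is the orbit of $z_p$. Thus $j<2$ for all other orbits.

The stabilizer of $g_OK'_p$ in $N_p$ is contained in $g_ON_pg_O^{-1}$, whose volume is $p^{-(n+2)j}$ times that of $N_p$. Hence $|O|$ is a power of $p$ that is at least $p^{(n+2)j}$. Moreover,
$$2k+(n+2)j-(\ell+1)j=k(2-j)\ge0 .$$
Taking absolute values in \eqref{hecke} and multiplying by $|\nu(m_1)|_p^{\ell+1}$, we obtain
$$A(w,m,\varphi')\le\max\Big(A(w,m_1,T_p\varphi'),\ \max_{O:\,j<2}A(w,m_1m_O,\varphi')\Big).$$
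Every term on the right has a smaller value of $\operatorname{ord}_p\nu$, and $T_p\varphi'\in\Lambda$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Part (c) of Theorem \ref{main}]
In the cases listed, the cusp forms of weight $\ell$ are spanned by algebraic ones, by \cite{P24} and \cite{P22}. Averaging over $K'$ preserves algebraicity, so the forms of level $K'$ have an algebraic basis. Apply Part (b) to the finitely many $K$-translates of each basis element, and multiply by a common denominator.
\end{proof}

\begin{rmk}
Two cases are not settled here. For $\ell\le n$, Part (a) bounds the denominators of $a_w(\varphi)$ for $w$ primitive in a given lattice. Our treatment of the other coefficients uses cohomology and does not apply in these weights. For $G_2$ in odd weight, and in weights $2$ and $4$, our results apply to the algebraic cusp forms, but we do not prove that these span all cusp forms.
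\end{rmk}

\end{document}
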